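\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=.8in]{geometry}

\newcommand{\cnum}{{\mathbb C}}
\newcommand{\real}{{\mathbb R}}
\newcommand{\seisuu}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\zbar}{\overline{z}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\pf}{{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\mbox{\rule{1.2mm}{3mm}}}
\def\Harm{\mathop{\rm Harm}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\End{\mathop{\rm End}\nolimits}
\def\Ker{\mathop{\rm Ker}\nolimits}
\def\Sym{\mathop{\rm Sym}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}

\newtheorem{thm}{Theorem}[section]
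\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{Classification of harmonic bundles with generic spectral curves\\
on non-compact Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the harmonic bundles with a generic spectral curve $\Sigma$ on an arbitrary non-compact Riemann surface, in every rank and with no condition at infinity. They form a compact infinite dimensional torus, homeomorphic to the space of unitary local systems of rank one on $\Sigma$. For every smooth $\Sigma$, we attach such a local system to each harmonic bundle, and we prove that all of them occur. We also prove that, for generic $\Sigma$, a harmonic metric compatible with a given symmetric pairing is unique.
\end{abstract}

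\section{Introduction}

\subsection{Harmonic bundles and spectral curves}

Consider a Higgs bundle $(E,\theta)$ of rank $r\geq 2$ on a connected Riemann surface $X$. A Hermitian metric $h$ of $E$ is harmonic if its Chern connection $\nabla_h=\delbar_E+\del_h$ satisfies Hitchin's equation $\nabla_h^2+[\theta,\theta_h^{\dagger}]=0$. The triple $(E,\theta,h)$ is then a harmonic bundle. The coefficients of the characteristic polynomial $T^r+q_1T^{r-1}+\cdots+q_r$ of $\theta$ give a point $q$ of the Hitchin base
\[
 \BB(X)=\bigoplus_{j=1}^rH^0(X,K_X^j),
\]
which carries the topology of locally uniform convergence. The polynomial cuts out the spectral curve $\Sigma=\Sigma_q\subset T^{\ast}X$. We call $\Sigma$ smooth if the polynomial and its differential have no common zero. In that case, we write $\MM(\Sigma)$ for the set of isomorphism classes of harmonic bundles with spectral curve $\Sigma$, and we put
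\[
 \TT(\Sigma)=\Hom\bigl(H_1(\Sigma,\seisuu),U(1)\bigr)
 =H^1(\Sigma,\real)\big/2\pi H^1(\Sigma,\seisuu).
\]
On a compact surface, $\MM(\Sigma)$ is described by the work of Hitchin, Simpson and Beauville-Narasimhan-Ramanan.

\begin{thm}[\mbox{\cite{Hitchin,s1,BNR}}]
\label{thm;compact}
Suppose that $X$ is compact and that $\Sigma$ is smooth and connected. Then $\MM(\Sigma)$ is a component of the Picard variety of $\Sigma$, and hence a copy of $\TT(\Sigma)$.
\hfill\qed
\end{thm}

For meromorphic Higgs fields on a compact surface with finitely many punctures, harmonic metrics are classified by filtered extensions \cite{s2,Biquard-Boalch,Mochizuki-KH}. On a compact bordered surface, those which are smooth up to the boundary are classified by their boundary values \cite{Donaldson}. Li and Mochizuki began the study of general non-compact surfaces. For the cyclic Higgs bundles given by an $r$-differential, they constructed complete diagonal metrics \cite{LM1}, and they classified the diagonal metrics for a class of essential singularities \cite{LM2}. They then proved the following theorem. (See \cite{LM4} for a further existence theorem in the Hitchin section.)

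\begin{thm}[\mbox{\cite{LM3}}]
\label{thm;LM}
Let $X$ be arbitrary. Suppose that $\theta$ has $r$ distinct eigenvalues at some point, and that it is self-adjoint for a non-degenerate holomorphic symmetric pairing $C$ of $E$. Then there is a harmonic metric compatible with $C$, i.e., one for which the isomorphism $E\simeq E^{\lor}$ given by $C$ is an isometry.
\hfill\qed
\end{thm}

The classification and uniqueness theorems of \cite{LM3} concern meromorphic Higgs fields, and the lack of a general theory beyond that case is pointed out there. One difficulty is that Theorem \ref{thm;compact} has no obvious analogue. Suppose that $X$ is non-compact and $\Sigma$ is smooth. All line bundles on $\Sigma$ are trivial, so there is only one Higgs bundle $(E,\theta)$ with spectral curve $\Sigma$. Its automorphism group is the group $\OO^{\ast}(\Sigma)$ of nowhere vanishing holomorphic functions, and
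\begin{equation}
\label{eq;quotient}
 \MM(\Sigma)=\Harm(E,\theta)\big/\OO^{\ast}(\Sigma),
\end{equation}
where $\Harm(E,\theta)$ is the space of all harmonic metrics. Thus the Higgs bundle does not distinguish any two points of $\MM(\Sigma)$. We shall show that the torus $\TT(\Sigma)$ nevertheless governs the classification.

\subsection{Harmonic bundles with a smooth spectral curve}

From now on, $X$ is non-compact. Its genus and its set of ends may be infinite. We give $\Harm(E,\theta)$ the topology of locally uniform convergence, and $\MM(\Sigma)$ the quotient topology. Our main result is the following.

\begin{thm}[Theorem \ref{thm;wall}, Theorem \ref{thm;generic}, Proposition \ref{prop;consequence}]
\label{thm;main}
For any non-compact Riemann surface $X$ and any $r\geq 2$, there is a dense $G_{\delta}$-subset $\BB^{\circ}\subset\BB(X)$ such that the following holds for $\Sigma=\Sigma_q$ with $q\in\BB^{\circ}$.
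\begin{itemize}
\item $\Sigma$ is smooth, connected and of infinite genus, and $\MM(\Sigma)$ is homeomorphic to $\TT(\Sigma)$.
\item $\Harm(E,\theta)$ is homeomorphic to the space of real harmonic functions on $\Sigma$. The action of $g\in\OO^{\ast}(\Sigma)$ corresponds to the addition of $\log|g|^2$.
\item Each non-degenerate symmetric pairing of $(E,\theta)$ has exactly one compatible harmonic metric. The classes of these metrics are exactly the $2$-torsion points of $\TT(\Sigma)$.
\end{itemize}
Moreover, $\BB^{\circ}$ is dense in each slice of $\BB(X)$ obtained by fixing $q_1,\ldots,q_{r-1}$.
\end{thm}

For instance, take $r=2$ and $q_1=0$, and let $X$ be the plane or the disc. The theorem says that the harmonic maps from $X$ to hyperbolic $3$-space with a given generic Hopf differential form a countably infinite product of circles, up to orientation preserving isometries.

The torus arises from a conservation law. Project the Chern connection of a harmonic metric to an eigenline of $\theta$, along the other eigenlines. The resulting connection is exactly flat. For two harmonic metrics $h,h'$, these connections differ by a holomorphic $1$-form $\eta(h',h)$ on $\Sigma$, which has no poles at the ramification points. We fix a metric $h_0$ provided by Theorem \ref{thm;LM}, and we define the {\em phase}
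\[
 \Phi:\MM(\Sigma)\longrightarrow\TT(\Sigma),\qquad
 \Phi(h)=\Im[\eta(h,h_0)].
\]
The next theorem needs no genericity beyond smoothness.

\begin{thm}[Theorem \ref{thm;phase}]
\label{thm;intro-phase}
For every smooth $\Sigma$, the space $\MM(\Sigma)$ is compact and metrizable, and $\Phi$ induces an isomorphism of integral \v{C}ech cohomology. Every unitary character of $H_1(\Sigma,\seisuu)$ is the phase of a harmonic metric.
\end{thm}

We give two explicit sufficient conditions for $\MM(\Sigma)$ to be a torus. The first is that the branch points are far apart on the scale set by the eigenvalue differences (Theorem \ref{thm;sparse}). In this case $\Phi$ itself is a homeomorphism, and we obtain the following.

\begin{cor}[\S\ref{subsection;cover}]
\label{cor;cover}
Let $\Sigma_0$ be a smooth spectral curve over a compact Riemann surface $X_0$. There is $\tau_0>0$ with the following property. If $X\to X_0$ is any non-compact unramified covering, and if $\Sigma$ is the pull back of $\tau\Sigma_0$ with $|\tau|\geq\tau_0$, then $\Phi:\MM(\Sigma)\to\TT(\Sigma)$ is a homeomorphism.
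\end{cor}

The second condition is that $X$ can be cut into compact pieces along suitable annuli on which the eigenvalues are far apart (Theorem \ref{thm;wall}). Nothing is assumed about the position of the branch points inside the pieces, and this is why the condition is generic. The homeomorphism is then a correction of $\Phi$, which depends on the annuli.

\begin{rem}
Some condition beyond smoothness is necessary for $\MM(\Sigma)\simeq\TT(\Sigma)$; see {\rm\S\ref{subsection;counter}}. We do not classify harmonic bundles with singular spectral curves. For those, we obtain only a uniqueness criterion for compatible metrics (Corollary {\rm\ref{cor;real}}). It settles the uniqueness in the transcendental example of {\rm\cite{LM3}}; see {\rm\S\ref{subsection;LMexample}}.
\hfill\qed
\end{rem}

\subsection{Related ideas}

Flat connections on the spectral line bundle appear in Arinkin's description of formal $\lambda$-connections \cite{Arinkin}, and $\eta$ is an analytic counterpart of that construction. Unitary flat line bundles on $\Sigma$ describe the limits of solutions with large Higgs field on compact surfaces \cite{MSWW,Fredrickson,Mochizuki-Szabo}. Here they classify exact solutions.

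The almost orthogonality of eigenlines (Proposition \ref{prop;decouple}) is a variant of estimates of Simpson \cite{s2} and Mochizuki \cite{Decouple}; see also \cite{Sagman-Smillie}. We include a proof because we need constants independent of the size of the eigenvalues. The use of Dirichlet problems on an exhaustion follows \cite{LM2,LM3}. The main new estimate is Proposition \ref{prop;rigid}, a contraction property for two harmonic metrics with $\eta=0$.

\section{The phase of a harmonic metric}

\subsection{Preliminaries}

We write $A\lesssim A'$ if $A\leq bA'$ for a constant $b$ depending only on $r$. The letter $c$ denotes positive constants depending only on $r$. We set $D(\rho)=\{|z|<\rho\}$ and $\Delta=\del_z\del_{\zbar}$. In a coordinate $z$, we write $\theta=f\,dz$. Where the eigenvalues $\lambda_1,\ldots,\lambda_r$ of $f$ are distinct, $\Pi_i$ denotes the projection to the $i$-th eigenline along the others. The {\em gap} is the conformal length element
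\[
 \gamma=\min_{i\neq j}|\lambda_i-\lambda_j|\,|dz|.
\]

\subsubsection{Smooth spectral curves}

Let $\Sigma$ be smooth. Let $p:\Sigma\to X$ be the projection, and let $Z\subset X$ be the discrete set of its critical values. We put $\Sigma_U=p^{-1}(U)$. By \cite{BNR}, a Higgs bundle with spectral curve $\Sigma$ is the direct image of a line bundle on $\Sigma$. The holomorphic functions on $\Sigma_U$ are therefore the endomorphisms of $(E,\theta)_{|U}$. We write $\Tr$ for the sum over the sheets of $p$, applied to functions, forms and cohomology classes.

No component of $\Sigma$ is compact. Hence line bundles on $\Sigma$ are trivial, and the period map
\begin{equation}
\label{eq;period}
 H^0(\Sigma,K_{\Sigma})\longrightarrow H^1(\Sigma,\cnum)
\end{equation}
is surjective \cite[\S28, \S30]{Forster}. The group $H_1(\Sigma,\seisuu)$ is free of countable rank, and we give $H^1$ and $\TT(\Sigma)$ the product topology. As a continuous linear surjection of Fr\'echet spaces, (\ref{eq;period}) is open. It has a continuous, not necessarily linear, section by the Bartle-Graves-Michael theorem \cite[Chapter II]{BP}.

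It follows that each class in $2\pi\ii H^1(\Sigma,\seisuu)$ is $[d\log g]$ for some $g\in\OO^{\ast}(\Sigma)$. Let $\HH(\Sigma)$ be the space of real harmonic functions. It also follows that $u\mapsto\Im[\del u]$ induces a homeomorphism
\begin{equation}
\label{eq;torus}
 \HH(\Sigma)\big/\{\log|g|^2\,|\,g\in\OO^{\ast}(\Sigma)\}\simeq\TT(\Sigma).
\end{equation}

The dual of $(E,\theta)$ has the same spectral curve, so it is isomorphic to $(E,\theta)$. Distinct eigenlines are orthogonal for the resulting pairing $C_0$, so $C_0$ is symmetric. The non-degenerate symmetric pairings of $(E,\theta)$ are $C_g=C_0(g\,\cdot,\cdot)$ with $g\in\OO^{\ast}(\Sigma)$. We fix a harmonic metric $h_0$ compatible with $C_0$.

\subsubsection{Comparison of harmonic metrics}

For Hermitian metrics $h$ and $h'=h(s\,\cdot,\cdot)$, we use the pointwise distance
\[
 d(h,h')=\sup_{v\neq0}\bigl|\log\bigl(|v|^2_{h'}/|v|_h^2\bigr)\bigr|.
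\]
Let $g$ be an automorphism which acts on the eigenvectors of $\theta$ by $g_1,\ldots,g_r$, and put $g^{\ast}h=h(g\,\cdot,g\,\cdot)$. Testing on eigenvectors gives
\begin{equation}
\label{eq;lower}
 \max_i\bigl|\log|g_i|^2\bigr|\leq d(h,g^{\ast}h).
\end{equation}
We use three standard facts.
\begin{description}
\item[(F1)] On a relatively compact domain with smooth boundary, each smooth metric on the boundary extends uniquely to a harmonic metric (\cite{Donaldson}, \cite[Proposition 2.1]{LM2}).
\item[(F2)] For a fixed Higgs bundle, $|\theta|_h$ is locally bounded, uniformly in the harmonic metric $h$ \cite[Lemma 2.7]{s5}.
\item[(F3)] A sequence of harmonic metrics at locally bounded distance from a fixed metric has a subsequence which converges locally in $C^{\infty}$ \cite[Proposition 2.6]{LM2}.
\end{description}

Let $v$ be a holomorphic section of a harmonic bundle with $fv=\lambda v$. Hitchin's equation reads $[\nabla_z,\nabla_{\zbar}]=-[f,f^{\dagger}]$, and it gives
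\begin{equation}
\label{eq;Bochner}
 \Delta|v|^2=|\nabla_zv|^2+|(f-\lambda)^{\dagger}v|^2,
 \qquad
 \Delta\log|v|^2\geq|(f-\lambda)^{\dagger}v|^2/|v|^2.
\end{equation}
The next lemma is a form of \cite[Lemma 3.1]{s1}.

\begin{lem}
\label{lem;subharmonic}
If $h$ and $h'$ are harmonic, then $d(h,h')$ is subharmonic. Where $d(h,h')\leq1$, the function $\sigma=\tr(s+s^{-1}-2)$ is comparable to $d(h,h')^2$ and to $|s-1|_h^2$, and
\begin{equation}
\label{eq;sigma}
 |\nabla_zs|_h^2+|[f,s]|_h^2\lesssim\Delta\sigma.
\end{equation}
In particular, if $d(h,h')\leq\delta\leq1$ on $D(\rho)$, then $\|\nabla_zs\|_{L^2(D(0.9\rho))}\lesssim\delta$.
\end{lem}
\pf
Apply (\ref{eq;Bochner}) to the identity, regarded as a section of $\Hom((E,h),(E,h'))$. Its squared norm is $\tr s$, its derivative is $s^{-1}\nabla_zs$, and the adjoint Higgs field sends it to $s^{-1}[f^{\dagger},s]$. Together with the same formula for $h$ and $h'$ exchanged, this gives (\ref{eq;sigma}). The same argument shows that $k^{-1}\log\tr\Sym^k(s^{\pm1})$ is subharmonic. Letting $k\to\infty$ proves the first claim. For the last claim, integrate (\ref{eq;sigma}) against a cut-off function.
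\hfill\qed

\subsection{The holomorphic $1$-form of two harmonic metrics}

Let $\Sigma$ be smooth, and let $h,h'\in\Harm(E,\theta)$. On the $i$-th sheet over $X\setminus Z$, we define
\[
 \eta(h',h)=\tr\bigl(\Pi_i(\del_{h'}-\del_h)\bigr)=\tr\bigl(\Pi_i\,s^{-1}\del_hs\bigr).
\]
Equivalently, let $v$ be a holomorphic frame of the $i$-th eigenline, and write $\Pi_i\del_hv=\alpha_hv$. Then $\eta(h',h)=\alpha_{h'}-\alpha_h$.

\begin{prop}
\label{prop;eta}
The form $\eta(h',h)$ extends to a holomorphic $1$-form on $\Sigma$, which depends continuously on $(h',h)$. We have
\[
 \eta(h'',h)=\eta(h'',h')+\eta(h',h),\qquad
 \eta(g^{\ast}h,h)=d\log g,\qquad
 \Tr\eta(h',h)=\del\log\det s.
\]
If $h$ is compatible with $C_g$, then $\eta(h,h_0)=\frac12d\log g$.
\end{prop}
\pf
Put $\xi=\del_{h'}-\del_h$ and $\eta=\eta(h',h)$. Let $a$ be a holomorphic function on $\Sigma_U$. Then $\Tr(a\eta)=\tr(a\xi)$ on $U\setminus Z$. Since $a$ commutes with $\theta$,
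\[
 \delbar\tr(a\xi)=-\tr\bigl(a\,[\theta,\theta^{\dagger}_{h'}-\theta^{\dagger}_h]\bigr)=0.
\]
Hence $\Tr(a\eta)$ extends holomorphically to $U$. Taking for $a$ the indicator function of a sheet, we see that $\eta$ is holomorphic over $X\setminus Z$.

Near a point over $Z$, write $p$ as $z=w^e$, and expand $\eta=\sum_k\eta_kw^k\,dw$. Take $a=w^j$ near this point and $a=0$ near the rest of the fiber, where $0\leq j<e$. Then
\[
 \Tr(a\eta)=\sum_{e|(k+j+1)}\eta_k\,z^{(k+j+1)/e-1}\,dz.
\]
Given $k<0$, choose $j$ with $e|(k+j+1)$. The corresponding exponent of $z$ is negative, so $\eta_k=0$. Thus $\eta$ is holomorphic. Continuity follows from (F3) and the maximum principle.

The first and third identities are immediate. The second follows from $\del_{g^{\ast}h}=g^{-1}\circ\del_h\circ g$. Finally, if $h$ is compatible with $C$, then $C$ is parallel for $\nabla_h$. Distinct eigenlines are $C$-orthogonal, so $dC(v,v)=2\alpha_hC(v,v)$. This gives the last claim.
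\hfill\qed

\vspace{.1in}
Thus the class $\Re[\eta(h,h_0)]\in H^1(\Sigma,\real)$ depends only on the point of $\MM(\Sigma)$, and so does $\Im[\eta(h,h_0)]$ modulo $2\pi H^1(\Sigma,\seisuu)$.

\begin{df}
For a continuous linear endomorphism $J$ of $H^1(\Sigma,\real)$, we define $\Phi_J:\MM(\Sigma)\to\TT(\Sigma)$ by
\[
 \Phi_J(h)=\Im[\eta(h,h_0)]-J\Re[\eta(h,h_0)].
\]
The phase $\Phi$ is the case $J=0$.
\hfill\qed
\end{df}

\begin{lem}
\label{lem;lift}
There is a continuous map $u_J:\Harm(E,\theta)\to\HH(\Sigma)$ which satisfies $u_J(g^{\ast}h)=u_J(h)+\log|g|^2$ and induces $\Phi_J$ through {\rm(\ref{eq;quotient})} and {\rm(\ref{eq;torus})}.
\end{lem}
\pf
Let $\varsigma$ be a continuous section of (\ref{eq;period}), and put $\eta=\eta(h,h_0)$. The holomorphic form $\eta-\varsigma\bigl((1+\ii J)\Re[\eta]\bigr)$ has the purely imaginary class $\ii(\Im[\eta]-J\Re[\eta])$. It is therefore $\del u$ for some $u\in\HH(\Sigma)$. On each component of $\Sigma$, fix a point not over $Z$ and an eigenvector $v$ belonging to it. Normalize $u$ to have the value $\log(|v|^2_h/|v|^2_{h_0})$ there. Then $u_J(h)=u$ has the required properties.
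\hfill\qed

\subsection{Harmonic metrics with a prescribed phase}

\subsubsection{Statement}

\begin{thm}
\label{thm;phase}
Let $\Sigma$ be smooth. Then $\MM(\Sigma)$ is compact and metrizable. Each $\Phi_J$ is surjective, and it induces an isomorphism of integral \v{C}ech cohomology.
\end{thm}

\subsubsection{Compactness}

\begin{lem}
\label{lem;compact}
For any sequence $h_j\in\Harm(E,\theta)$, there are $g_j\in\OO^{\ast}(\Sigma)$ such that a subsequence of $g_j^{\ast}h_j$ converges.
\end{lem}
\pf
We pass to diagonal subsequences without further mention. Cover $X$ by countably many coordinate discs $U_{\alpha}$, with larger coordinate discs $U_{\alpha}\Subset U'_{\alpha}\Subset X$.

First we work on one disc. By (F2), the curvature of $h_j$ is uniformly bounded on $U'_{\alpha}$. By (F1) with zero Higgs field, there is a flat metric $k_j$ on $U'_{\alpha}$ with the boundary values of $h_j$. For $h_j=k_j(s_j\cdot,\cdot)$, the functions $\Delta\log\tr s_j^{\pm1}$ are uniformly bounded below \cite[Lemma 3.1]{s1}. Hence $d(h_j,k_j)$ is uniformly bounded.

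In $k_j$-orthonormal holomorphic frames, the Higgs field is therefore given by uniformly bounded holomorphic matrices $f_j$. We may assume that $f_j\to f_{\infty}$. The limit has the same smooth spectral curve, so it comes from a trivial line bundle on $\Sigma_{U'_{\alpha}}$. A generator $v$ gives a frame $v,f_{\infty}v,\ldots,f_{\infty}^{r-1}v$. For large $j$, the vectors $f_j^kv$ $(0\leq k<r)$ form a frame on $U_{\alpha}$ whose Gram matrix for $h_j$ is uniformly bounded above and below. Let $e$ generate the line bundle of $(E,\theta)$. Then $f^ke\mapsto f_j^kv$ defines an automorphism $g_{\alpha,j}\in\OO^{\ast}(\Sigma_{U_{\alpha}})$. By (F3), we may assume that $g_{\alpha,j}^{\ast}h_j$ converges on $U_{\alpha}$.

Next we patch. By (\ref{eq;lower}) and Montel's theorem, we may assume that the ratios $g_{\alpha,j}/g_{\beta,j}$ converge to nowhere vanishing functions. Put $\eta_j=\eta(h_j,h_0)$. The forms $\eta_j+d\log g_{\alpha,j}$ converge. Dividing a loop into arcs over the $U_{\alpha}$, we see that $\exp\oint\eta_j$ converges in $\cnum^{\ast}$ for each loop in $\Sigma$. Hence $[\eta_j]$ converges after the addition of suitable classes in $2\pi\ii H^1(\Sigma,\seisuu)$. Because (\ref{eq;period}) is open, there are $g_j\in\OO^{\ast}(\Sigma)$ such that $\eta_j+d\log g_j$ converges.

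Now $d\log(g_j/g_{\alpha,j})$ converges for every $\alpha$. On each component of $\Sigma$, rescale $g_j$ so that one of the ratios $g_j/g_{\alpha,j}$ is $1$ at a fixed point. By connectedness, all these ratios converge to nowhere vanishing functions. Hence $g_j^{\ast}h_j$ converges.
\hfill\qed

\vspace{.1in}
If $h_j$ and $g_j^{\ast}h_j$ both converge, then a subsequence of $g_j$ converges in $\OO^{\ast}(\Sigma)$ by (\ref{eq;lower}). So the orbit relation is closed. The quotient map is open, and hence $\MM(\Sigma)$ is Hausdorff and second countable. By Lemma \ref{lem;compact}, it is compact and metrizable.

\subsubsection{Proof of Theorem \ref{thm;phase}}

Choose an exhaustion $X_1\Subset X_2\Subset\cdots$ by domains whose boundaries are smooth and avoid $Z$. Put $\Sigma_k=\Sigma_{X_k}$, $\MM_k=\MM(\Sigma_k)$ and $\TT_k=\TT(\Sigma_k)$. These two spaces are compact, and the phases $\Phi^{(k)}:\MM_k\to\TT_k$ commute with restriction.

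We have $\TT(\Sigma)=\varprojlim\TT_k$. The map $\MM(\Sigma)\to\varprojlim\MM_k$ is surjective because harmonic bundles can be glued. It is injective by (\ref{eq;lower}) and Montel's theorem. So it is a homeomorphism.

For $u\in\HH(\Sigma_{k+1})$, let $b(u)$ be the metric of $E_{|\del X_k}$ for which the eigenlines are orthogonal, and which equals $e^uh_0$ on each of them. Let $S_k(u)$ be its harmonic extension to $X_k$. By Lemma \ref{lem;subharmonic}, $S_k$ is continuous, and
\[
 S_k(u+\log|g|^2)=g^{\ast}S_k(u).
\]
It thus induces $S_k:\TT_{k+1}\to\MM_k$. We claim that both compositions with the phase are homotopic to restriction maps.

The class $\Im[\eta(S_k(u),h_0)-\del u]\in H^1(\Sigma_k,\real)$ is unchanged when $\log|g|^2$ is added to $u$. Hence $\Phi^{(k)}\circ S_k$ differs from the restriction $\TT_{k+1}\to\TT_k$ by a continuous map to a vector space, and the two are homotopic.

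For a harmonic metric $h$ on $X_{k+1}$, let $u_0(h)\in\HH(\Sigma_{k+1})$ be given by Lemma \ref{lem;lift} with $J=0$. Solve the Dirichlet problem on $X_k$ with boundary value $(1-\tau)h+\tau\,b(u_0(h))$, for $0\leq\tau\leq1$. The solution is continuous in $(h,\tau)$, and it is equivariant under $\OO^{\ast}(\Sigma_{k+1})$. It gives a homotopy from the restriction $\MM_{k+1}\to\MM_k$ to $S_k\circ\Phi^{(k+1)}$. This proves the claim.

\v{C}ech cohomology takes inverse limits of compact Hausdorff spaces to direct limits. By the claim, $\Phi^{\ast}$ is an isomorphism. The maps $\Phi_{\tau J}$ give a homotopy from $\Phi$ to $\Phi_J$, so $\Phi_J^{\ast}$ is also an isomorphism.

Write $\TT(\Sigma)$ as a product of circles, and project to a finite subproduct $U(1)^N$. The top class of $U(1)^N$ pulls back non-trivially to $\TT(\Sigma)$, and hence to $\MM(\Sigma)$. Therefore $\MM(\Sigma)\to U(1)^N$ omits no point. The image of $\Phi_J$ is thus dense and compact, so $\Phi_J$ is surjective.
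\hfill\qed

\subsubsection{Consequences of injectivity}

\begin{prop}
\label{prop;consequence}
Suppose that $\Sigma$ is smooth and connected, and that $\Phi_J$ is injective. Then $\Phi_J$ and $u_J$ are homeomorphisms. Each $C_g$ has a unique compatible harmonic metric, and $\Phi_J$ identifies the classes of these metrics with the $2$-torsion points of $\TT(\Sigma)$.
\end{prop}
\pf
By Theorem \ref{thm;phase}, $\Phi_J$ is a homeomorphism. By equivariance, $u_J$ is surjective. If $u_J(h)=u_J(h')$, then $h'=g^{\ast}h$ with $|g|=1$. Such a $g$ is constant, so $h'=h$. Suppose that $u_J(h_j)$ converges, and take $g_j$ as in Lemma \ref{lem;compact}. Along a subsequence, $\log|g_j|^2$ converges, so $g_j$ and $h_j$ converge along a further subsequence. Hence $u_J$ is proper, and it is a homeomorphism.

By Theorem \ref{thm;LM}, $C_g$ has a compatible harmonic metric $h$. By Proposition \ref{prop;eta}, $\Phi_J(h)=\frac12\Im[d\log g]$. This is a $2$-torsion point, and every such point arises from some $g$. If $h'$ is also compatible with $C_g$, then $\eta(h',h)=0$. By injectivity, $h'=g_1^{\ast}h$ with $d\log g_1=0$, so $h'$ is a constant multiple of $h$. Compatibility forces this constant to be $1$.
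\hfill\qed

\section{Local estimates}

In \S\ref{subsection;decouple} and \S\ref{subsection;rigid}, we consider a Higgs bundle on $D(1)$ with $\gamma\geq t|dz|$. The symbol $\epsilon$ stands for quantities of the form $be^{-ct}$, where $b,c>0$ depend only on $r$ and may change from line to line. We assume that $t$ exceeds a constant depending only on $r$, so that each such quantity is as small as needed.

\subsection{Almost orthogonality of the eigenlines}
\label{subsection;decouple}

Let $v_1,\ldots,v_r$ be holomorphic frames of the eigenlines.

\begin{prop}
\label{prop;decouple}
For any harmonic metric $h$ and any $i\neq j$, we have
\[
 |\Pi_i|_h^2\leq1+\epsilon,\qquad
 |h(v_i,v_j)|\leq\epsilon|v_i|_h|v_j|_h
 \quad\mbox{on }D(0.8),
 \qquad
 \|\nabla_z\Pi_i\|_{L^2(D(0.75))}\leq\epsilon.
\]
\end{prop}
\pf
For $I\subset\{1,\ldots,r\}$, put $v_I=\bigwedge_{i\in I}v_i$. We set
\[
 \Psi=\sum_I\log\frac{|v_I|^2\,|v_{I^c}|^2}{|v_1\wedge\cdots\wedge v_r|^2}.
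\]
Each term is non-negative and independent of the scaling of the $v_i$. It is subharmonic by (\ref{eq;Bochner}), since $\det h$ is flat. The term for $I=\{i\}$ is $\log|\Pi_i|^2$.

At a given point, orthonormalize $v_1,\ldots,v_r$ to obtain $e_1,\ldots,e_r$. In this base, $f$ is upper triangular. Let $N$ be its strictly upper triangular part. For $I=\{1,\ldots,j\}$, (\ref{eq;Bochner}) gives $\Delta\log|v_I|^2\geq\sum_{k\leq j<l}|N_{kl}|^2$. Hence $\Delta\Psi\geq|N|^2$.

Put $\nu=|N|/t$, and rescale so that $v_l=e_l+\sum_{k<l}x_{kl}e_k$ at the point. Solving the triangular system for the eigenvectors gives $|x_{kl}|\lesssim\nu(1+\nu)^r$. We have $|v_1\wedge\cdots\wedge v_r|=1$. The coefficient of $e_I$ in $v_I$ is $1$, and the other coefficients are polynomials in the $x_{kl}$ without constant term. Therefore $\Psi\lesssim\log(1+\nu^2)$, and
\begin{equation}
\label{eq;KO}
 \Delta\Psi\geq t^2\nu^2\geq ct^2(\Psi+\Psi^2).
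\end{equation}
For $\rho<1$, the function $y=6c^{-1}t^{-2}(\rho^2-|z|^2)^{-2}$ satisfies $\Delta y\leq ct^2y^2$ on $D(\rho)$, and it is infinite on the boundary. So $\Psi\lesssim1$ on $D(0.9)$. Around $z_0\in D(0.8)$, compare $\Psi$ on the disc of radius $0.1$ with a multiple of
\[
 \cosh\bigl(\sqrt c\,t\Re(z-z_0)\bigr)+\cosh\bigl(\sqrt c\,t\Im(z-z_0)\bigr).
\]
The linear term of (\ref{eq;KO}) gives $\Psi(z_0)\leq\epsilon$. This proves the first inequality.

The second follows because $|\Pi_i|^{-1}$ is the sine of the angle between $v_i$ and the span of the other eigenvectors. By (\ref{eq;Bochner}) for $\End(E)$, we have $|\nabla_z\Pi_i|^2\leq\Delta(|\Pi_i|^2-1)$. Integration against a cut-off function gives the third.
\hfill\qed

\vspace{.1in}
Hence, on $D(0.8)$, there are mutually orthogonal Hermitian projections $\Pi_i'$ with sum $1$ and $|\Pi_i-\Pi_i'|\leq\epsilon$. In particular, $|\Pi_i-\Pi_i^{\dagger}|\leq\epsilon$. For $\varphi=\sum\varphi_i\Pi_i$, we have
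\[
 e^{\pm\varphi}=\sum e^{\pm\varphi_i}\Pi'_i+\sum(e^{\pm\varphi_i}-1)(\Pi_i-\Pi_i').
\]
Taking operator norms gives a complement to (\ref{eq;lower}):
\begin{equation}
\label{eq;upper}
 d\bigl(h,(e^{\varphi})^{\ast}h\bigr)\leq2\max_i|\Re\varphi_i|+\epsilon\min\bigl(1,\max_i|\varphi_i|\bigr).
\end{equation}

\subsection{Harmonic metrics with the same abelian connection}
\label{subsection;rigid}

Let $h,h'$ be harmonic metrics with $\eta(h',h)=0$. This condition is preserved when $h'$ is replaced with $(e^a)^{\ast}h'$ for a locally constant real function $a$ on the spectral curve. For an open set $U$, we put
\begin{equation}
\label{eq;delta}
 \delta(U)=\inf_a\ \sup_U\ d\bigl(h,(e^a)^{\ast}h'\bigr),
\end{equation}
where $a$ ranges over the locally constant real functions on $\Sigma_U$.

\begin{prop}
\label{prop;rigid}
We have $\delta(D(1/2))\leq\epsilon$ and $\delta(D(1/4))\leq\epsilon\,\delta(D(1/2))$.
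\end{prop}
\pf
Since $\nabla_zv_i=\Pi_i\nabla_zv_i+(\nabla_z\Pi_i)v_i$, the form $\del\log|v_i|_h^2$ differs from $\alpha_h$ by at most $|\nabla_z\Pi_i|\,|dz|$. The same holds for $h'$, and $\alpha_{h'}=\alpha_h$. So the real function $b_i=\log(|v_i|^2_{h'}/|v_i|^2_h)$ satisfies $\|db_i\|_{L^2(D(0.75))}\leq\epsilon$. Adjust $h'$ by constants so that each $b_i$ has mean zero on this disc. Then $\|b_i\|_{L^2}\leq\epsilon$ by the Poincar\'e inequality. By Proposition \ref{prop;decouple}, $d(h,h')\leq\max|b_i|+\epsilon$. The mean value inequality for $d(h,h')$ gives the first claim.

For the second, we may assume that $\delta:=\delta(D(1/2))$ is positive and that $d(h,h')\leq2\delta$ on $D(1/2)$. Put $A=s-1$ and $x_i=\tr(\Pi_iA)$. We have $|A|\lesssim\delta\leq\epsilon$, and $\|\nabla_zA\|_{L^2(D(0.45))}\lesssim\delta$ by Lemma \ref{lem;subharmonic}.

We first estimate the diagonal entries $x_i$. The condition $\eta=0$ says that
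\[
 \tr(\Pi_i\nabla_zA)=\tr\bigl(\Pi_i(1-s^{-1})\nabla_zA\bigr),
\]
so $|\tr(\Pi_i\nabla_zA)|\leq\epsilon|\nabla_zA|$. As $A$ is Hermitian, $\tr(\Pi_i\nabla_{\zbar}A)$ is the conjugate of $\tr(\Pi_i^{\dagger}\nabla_zA)$, and it satisfies the same bound. Hence
\[
 |dx_i|\lesssim\epsilon|\nabla_zA|+\delta|\nabla_z\Pi_i|,
 \qquad
 \|dx_i\|_{L^2(D(0.45))}\leq\epsilon\delta.
\]
We also have $|\Im x_i|\leq\epsilon\delta$. So there are real constants $a_i$ with $|a_i|\lesssim\delta$ and $\|x_i-a_i\|_{L^2(D(0.45))}\leq\epsilon\delta$. Put $a=\sum a_i\Pi_i$, and replace $h'$ with $(e^{-a/2})^{\ast}h'$. Then $s$ becomes $e^{-a^{\dagger}/2}se^{-a/2}=1+A-a+O(\epsilon\delta)$. After this replacement,
\begin{equation}
\label{eq;diag}
 |A|\lesssim\delta\quad\mbox{on }D(1/2),\qquad
 \|x_i\|_{L^2(D(0.45))}\leq\epsilon\delta.
\end{equation}

The other entries are controlled by $\Pi_i[f,A]\Pi_j=(\lambda_i-\lambda_j)\Pi_iA\Pi_j$. With (\ref{eq;sigma}), this gives a constant $b$, depending only on $r$, such that
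\begin{equation}
\label{eq;massive}
 \sigma\leq b\Bigl(t^{-2}\Delta\sigma+\sum|x_i|^2\Bigr).
\end{equation}
Fix smooth functions $\beta$ and $\chi_0$ with values in $[0,1]$. We take $\beta=0$ on $D(0.3)$ and $\beta=1$ outside $D(0.35)$. We take $\chi_0=1$ on $D(0.4)$, with compact support in $D(0.45)$. Put $\chi=\chi_0e^{-\kappa t\beta}$. If $\kappa>0$ is small in terms of $b$, then $bt^{-2}\Delta\chi\leq\chi/2+\epsilon$. Multiply (\ref{eq;massive}) by $\chi$, integrate by parts, and use (\ref{eq;diag}). We obtain
\[
 \int_{D(0.3)}\sigma\leq\int\chi\sigma\leq\epsilon\delta^2.
\]
Since $\sigma$ is subharmonic, $d(h,h')^2\lesssim\sigma\leq\epsilon\delta^2$ on $D(1/4)$.
\hfill\qed

\subsection{Complements}

The next lemma is used on an arbitrary surface to combine the local estimates.

\begin{lem}
\label{lem;chain}
Let $U_1,\ldots,U_N$ be connected open sets on which the eigenvalues are distinct and $\eta(h',h)=0$. Suppose that {\rm(\ref{eq;upper})} holds there for $h'$, with $\epsilon\leq1$. Then $\delta(\bigcup U_j)\lesssim N\max_j\delta(U_j)$.
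\end{lem}
\pf
Take $\delta_1>\max\delta(U_j)$, and choose $a_j$ on $\Sigma_{U_j}$ with $d(h,(e^{a_j})^{\ast}h')\leq\delta_1$. By (\ref{eq;lower}), $|a_j-a_k|\leq\delta_1$ where both are defined. The sets $\Sigma_{U_j}$ have at most $rN$ components in total. So there is a locally constant $a$ on their union with $|a-a_j|\leq rN\delta_1$ for all $j$. Now apply (\ref{eq;upper}) to $a-a_j$.
\hfill\qed

\vspace{.1in}
Proposition \ref{prop;decouple} also gives a uniqueness criterion which allows singular spectral curves. Its linear algebra is that of \cite{Mochizuki-Szabo}.

\begin{cor}
\label{cor;real}
Let $(E,\theta,C)$ be as in Theorem {\rm\ref{thm;LM}}. Suppose that there are relatively compact open sets $Y_k$ exhausting $X$ and numbers $t_k\to\infty$ with the following property: each point of $\del Y_k$ is $\iota(0)$ for a holomorphic map $\iota:D(1)\to X$ with $\iota^{\ast}\gamma\geq t_k|dz|$. Then the compatible harmonic metric is unique.
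\end{cor}
\pf
At a point of $\del Y_k$, normalize the eigenvectors by $C(v_i,v_i)=1$. Then $\Pi_i=C(v_i,\cdot)\,v_i$. For a compatible metric, this gives $|v_i|_h^2=|\Pi_i|_h$. By Proposition \ref{prop;decouple}, the matrix $(h(v_i,v_j))$ is within $be^{-ct_k}$ of the identity. So the distance between two compatible harmonic metrics tends to $0$ uniformly on $\del Y_k$. It is subharmonic, and hence it vanishes.
\hfill\qed

\section{Classification of harmonic metrics}

\subsection{Spectral curves with separated branch points}

Let $\mu$ be a conformal length element on $X$. We call it {\em uniform} if each $x\in X$ is the center of a holomorphic chart $z:U_x\simeq D(1)$ in which $|dz|\leq\mu\leq2|dz|$. We write $U_x(\rho)=\{|z|<\rho\}$. This set contains the $\mu$-ball of radius $\rho$ around $x$, and it lies in the ball of radius $2\rho$.

\begin{thm}
\label{thm;sparse}
There is $t_0>0$, depending only on $r$, with the following property. Let $\Sigma$ be smooth and $\mu$ uniform. Suppose that distinct points of $Z$ are at distance at least $3$, and that $\gamma\geq t_0\mu$ at all points whose distance from $Z$ is at least $1/10$. Then $\Phi:\MM(\Sigma)\to\TT(\Sigma)$ is a homeomorphism.
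\end{thm}
\pf
By Theorem \ref{thm;phase}, only injectivity is needed. Suppose that $\Phi(h)=\Phi(h')$, and put $\eta=\eta(h',h)$. After applying an automorphism to $h'$, we have $\Im\eta=dy$ for a real function $y$ on $\Sigma$.

Let $U$ be an open set such that $\eta$ is exact on $\Sigma_U$. Choose a primitive $\psi$ with $\Im\psi=y$. Then $\eta((e^{-\psi})^{\ast}h',h)=0$, and we define $\delta(U)$ by (\ref{eq;delta}) for this pair. Two choices of $\psi$ differ by a locally constant real function. Hence $\delta(U)$ is well defined, and it is monotone in $U$.

Let $S$ be the set of points at distance at least $1/4$ from $Z$. For $x\in S$, Proposition \ref{prop;rigid} applies to $U_x(1/20)$ after rescaling, with $t=t_0/20$. Hence $\delta^{\ast}=\sup_{x\in S}\delta(U_x(1/80))$ is finite, and
\begin{equation}
\label{eq;contract}
 \delta(U_x(1/80))\leq\epsilon\,\delta(U_x(1/40))\qquad(x\in S).
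\end{equation}

Let $x\in Z$. The circle $\del U_x(1/2)$ lies in $S$. Cover it by a bounded number of $\mu$-balls of radius $1/80$ centered on it, and let $V$ be their union. Lemma \ref{lem;chain} gives $\delta(V)\lesssim\delta^{\ast}$. Because $x$ is the only point of $Z$ in $U_x$, the components of $\Sigma_{U_x}$ are discs, and each contains exactly one component of $\Sigma_V$. So $\eta$ is exact on $\Sigma_{U_x}$, and locally constant functions on $\Sigma_V$ extend to $\Sigma_{U_x}$. The maximum principle gives
\[
 \delta(U_x(1/2))\lesssim\delta^{\ast}\qquad(x\in Z).
\]

Every $\mu$-ball of radius $1/80$ is either centered in $S$ or contained in one of these discs. Its $\delta$ is therefore $\lesssim\delta^{\ast}$. For $x\in S$, we can cover $U_x(1/40)$ by a bounded number of such balls inside $U_x(3/80)$, where (\ref{eq;upper}) holds. By Lemma \ref{lem;chain} and (\ref{eq;contract}), we obtain $\delta^{\ast}\lesssim\epsilon\delta^{\ast}$. So $\delta^{\ast}=0$ if $t_0$ is large.

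Thus $X$ is covered by open discs $U$ with $\delta(U)=0$. A minimizing sequence in (\ref{eq;delta}) is bounded by (\ref{eq;lower}). Hence $h'=(e^{\psi})^{\ast}h$ on $U$, for a primitive $\psi$ with $\Im\psi=y$. This equality determines $\Re\psi$, so the local functions $\psi$ agree on overlaps. They define a global automorphism.
\hfill\qed

\subsection{Spectral curves with walls}

\subsubsection{Statement}

\begin{df}
Let $R>0$. An $R$-wall is a holomorphically embedded annulus
\[
 W=\{w\in\cnum\,|\,|\Re w|\leq m\}\big/2\pi\ii\seisuu\subset X,\qquad 0<m\leq1,
\]
which satisfies the following conditions.
\begin{itemize}
\item Its core $\{\Re w=0\}$ separates $X$.
\item $\gamma>Rm^{-1}\log(2/m)\,|dw|$ on $W$.
\item $\Sigma_W$ is connected.
\end{itemize}
A system of $R$-walls is a locally finite family of disjoint $R$-walls whose cores cut $X$ into relatively compact domains. The closures of these domains are called the pieces.
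\hfill\qed
\end{df}

\begin{thm}
\label{thm;wall}
There is $R_0>0$, depending only on $r$, with the following property. If a smooth $\Sigma$ has a system of $R_0$-walls, then $\Sigma$ is connected, and $\Phi_J:\MM(\Sigma)\to\TT(\Sigma)$ is a homeomorphism for the operator $J$ constructed below.
\end{thm}

\subsubsection{The operator $J$}

Let $Q$ be a piece, and let $W$ be a wall whose core lies in $\del Q$. Choose the sign of $w$ so that $Q$ is on the side $\Re w\geq0$. Since $\Sigma_W$ is connected, $\zeta=e^{w/r}$ is a coordinate on it. Attach the discs $\{|e^w|\leq1\}$ to $Q$ and $\{|\zeta|\leq1\}$ to $\Sigma_Q$, for all such $W$. We obtain compact Riemann surfaces $\widehat Q$ and $\widehat\Sigma_Q$, and $p$ extends to them by $\zeta\mapsto\zeta^r$. Each component of $\Sigma_Q$ meets $\Sigma_W$. Hence $\Sigma_Q$ and $\Sigma$ are connected.

We have $H^1(\Sigma,\real)=p^{\ast}H^1(X,\real)\oplus\Ker\Tr$. The preimage of a core is a single circle, so a class in $\Ker\Tr$ has no period on it. The restriction of such a class to $\Sigma_Q$ therefore extends uniquely to $\widehat\Sigma_Q$. Since every core separates, the adjacency graph of the pieces is a tree. The Mayer-Vietoris sequences of $\Sigma$ and $X$ give a topological isomorphism
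\[
 \Ker\Tr\simeq\prod_Q\Ker\Bigl(\Tr:H^1(\widehat\Sigma_Q,\real)\to H^1(\widehat Q,\real)\Bigr).
\]
On each factor, define $J$ by requiring that $\alpha+\ii J\alpha$ is the class of a holomorphic $1$-form on $\widehat\Sigma_Q$. This operator preserves the factor, because $\Tr$ respects the Hodge decomposition. We set $J=0$ on $p^{\ast}H^1(X,\real)$.

\subsubsection{Normalizations}

Suppose that $\Phi_J(h)=\Phi_J(h')$, and put $\eta=\eta(h',h)$. After applying an automorphism to $h'$, we have $\Im[\eta]=J\Re[\eta]$. In particular, $\Im[\Tr\eta]=0$. The form $\Tr\eta=\del\log\det s$ has purely imaginary periods, so it is exact. Thus $\log\det s$ is the real part of a holomorphic function on $X$. Applying a scalar automorphism, without changing $[\eta]$, we arrange that
\[
 \det h'=\det h,\qquad\Tr\eta=0.
\]

For a wall $W$, there is now a unique holomorphic function $\psi_W$ on $\Sigma_W$ with $d\psi_W=\eta$ and $\Tr\psi_W=0$. The metric $h_W=(e^{-\psi_W})^{\ast}h'$ satisfies $\eta(h_W,h)=0$ and $\det h_W=\det h$.

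For a piece $Q$, let $Q^+$ be its union with the adjacent walls. We regard $\Sigma_{Q^+}$ as a subset of $\widehat\Sigma_Q$. By the definition of $J$, there is a holomorphic $1$-form $\omega_Q$ on $\widehat\Sigma_Q$ such that $\Tr\omega_Q=0$ and $\eta-\omega_Q$ is exact on $\Sigma_{Q^+}$. Write $\eta-\omega_Q=d\psi_Q$ with $\Tr\psi_Q=0$, and put
\[
 h_Q=(e^{-\psi_Q})^{\ast}h',\qquad a_Q=\max_Q\,d(h,h_Q).
\]

For $W$ adjacent to $Q$, set $\varphi=\psi_W-\psi_Q$. Then
\[
 h_Q=(e^{\varphi})^{\ast}h_W,\qquad d\varphi=\omega_Q=\eta(h_Q,h).
\]
Hence $\varphi$ extends holomorphically to the disc $\{|\zeta|<e^{m/r}\}$. The identity $\Tr\varphi=0$ persists there, so $\varphi(0)=0$.

\subsubsection{Proof of Theorem \ref{thm;wall}}

Fix $Q$. By subharmonicity, $a_Q$ is attained on the core of an adjacent wall $W$. Let $Q'$ be the piece on the other side, and put
\[
 a=\min\bigl(1,\max(a_Q,a_{Q'})\bigr).
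\]
We shall prove that $a_Q\leq a/2$. We apply the local estimates to discs of radius $m/2$ centered in $\{|\Re w|\leq m/2\}$. After rescaling, $t=\frac12R_0\log(2/m)$. So $\epsilon\lesssim(m/2)^{cR_0}$, and (\ref{eq;upper}) holds for $|\Re w|<0.9m$.

\begin{lem}
\label{lem;phi}
If $a_Q\leq1$, then $|\varphi|\lesssim a_Q/m$ on $\{|\zeta|\leq e^{m/(2r)}\}$.
\end{lem}
\pf
A disc of radius $m/4$ centered on $\{\Re w=m/2\}$ lies in $Q$. Write $h_Q=h(s_Q\cdot,\cdot)$. On the concentric disc of radius $m/8$, Lemma \ref{lem;subharmonic} gives $\|\nabla_ws_Q\|_{L^2}\lesssim a_Q$. The function $d\varphi/dw=\tr(\Pi_is_Q^{-1}\nabla_ws_Q)$ is holomorphic, so it is $\lesssim a_Q/m$ at the center. The preimage of $\{\Re w=m/2\}$ is one circle of length $2\pi r$, and $\Tr\varphi=0$. This gives the bound on that circle, and hence inside it.
\hfill\qed

\begin{lem}
\label{lem;wall}
We have $d(h,h_W)\lesssim\epsilon a/m^2$ on $\{|\Re w|\leq m/4\}$.
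\end{lem}
\pf
Let $\delta'$ be the maximum of $d(h,h_W)$ on $\{|\Re w|\leq m/2\}$. Suppose that $a<1$. By Lemma \ref{lem;phi} and (\ref{eq;upper}),
\[
 d(h,h_W)\leq a_Q+d(h_Q,h_W)\lesssim a/m\qquad\mbox{on }\{\Re w=m/2\}.
\]
Using $Q'$ instead, we get the same bound on $\{\Re w=-m/2\}$. So $\delta'\lesssim a/m$. Whether or not $a<1$, we therefore have $\min(1,\delta')\lesssim a/m$.

Cover $\{|\Re w|\leq m/4\}$ by $O(1/m)$ discs of radius $m/8$ centered in it, and let $V$ be their union. For the pair $(h,h_W)$, Proposition \ref{prop;rigid} bounds $\delta$ of each disc by $\epsilon\min(1,\delta')$. Lemma \ref{lem;chain} then gives $\delta(V)\lesssim\epsilon a/m^2$. Since $\Sigma_V$ is connected, the infimum defining $\delta(V)$ is taken over the scalar multiples $e^bh_W$, $b\in\real$. As $\det h_W=\det h$, we have $|b|\leq d(h,e^bh_W)$. Hence $d(h,h_W)\leq2\delta(V)$ on $V$.
\hfill\qed

\vspace{.1in}
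Let $M(x)$ be the maximum of $2|\Re\varphi|$ on $\{|\zeta|=e^{x/r}\}$. By (\ref{eq;lower}) and Lemma \ref{lem;wall},
\[
 M(m/4)\leq a_Q+O(\epsilon a/m^2).
\]
The harmonic functions $M(m/4)\pm2\Re\varphi$ are non-negative on $\{|\zeta|\leq e^{m/(4r)}\}$, and they equal $M(m/4)$ at $0$. Harnack's inequality gives $M(0)\leq(1-cm)M(m/4)$. On the core, we use (\ref{eq;upper}) and both lemmas to obtain
\[
 a_Q\leq\max_{\Re w=0}\bigl(d(h,h_W)+d(h_W,h_Q)\bigr)
 \leq(1-cm)a_Q+O(\epsilon a/m^2).
\]
Thus $a_Q\lesssim\epsilon a/m^3$. If $R_0$ is large in terms of $r$, this gives $a_Q\leq a/2$ for every $m\in(0,1]$.

It follows first that $a_Q\leq1/2$ for all $Q$, and then that $\sup a_Q\leq\frac12\sup a_Q$. Hence $h_Q=h$ on every piece. Consequently $\omega_Q=0$, and $\varphi=0$ because $\varphi(0)=0$. The functions $\psi_Q$ therefore agree on the walls. They define a holomorphic function $\psi$ on $\Sigma$ with $h'=(e^{\psi})^{\ast}h$. So $\Phi_J$ is injective, and Proposition \ref{prop;consequence} completes the proof.
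\hfill\qed

\subsection{Generic spectral curves}

\begin{thm}
\label{thm;generic}
There is a $G_{\delta}$-subset $\BB^{\circ}\subset\BB(X)$, dense in each slice with $q_1,\ldots,q_{r-1}$ fixed, such that $\Sigma_q$ is smooth, has infinite genus and has a system of $R_0$-walls for every $q\in\BB^{\circ}$.
\end{thm}
\pf
Let $L_k$ be an exhaustion of $X$ by compact sets. Let $\BB'_k$ be the open set of those $q$ for which $\Sigma_q$ is smooth over $L_k$. Choose a nowhere vanishing holomorphic $1$-form $\omega$ on $X$. By Sard's theorem, replacing $q_r$ with $q_r-b\,\omega^r$ makes the spectral curve smooth for almost every $b\in\cnum$. So $\BB_k'$ is dense in each slice.

Let $\BB''_k$ be the set of those $q$ for which there is a compact bordered subsurface $Y\supset L_k$ with the following properties.
\begin{itemize}
\item The components of $\del Y$ are the cores of disjoint $R_0$-walls which do not meet $L_k$.
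\item The discriminant has at least $k$ zeros in $Y$, counted with multiplicity.
\end{itemize}
This set is open. To prove that it is dense in each slice, take any $q$ and any compact set $L\supset L_k$.

There is a compact connected bordered subsurface $Y$, with $L$ in its interior, such that each complementary component is non-compact and has a single boundary circle \cite[Chapter I]{Ahlfors-Sario}. In particular, each boundary circle separates $X$. Choose a holomorphic $r$-differential $G$ with $r$ simple zeros in an outer collar of each boundary circle. Moving a circle across one such zero multiplies the monodromy of $G^{1/r}$ by $e^{\pm2\pi\ii/r}$. After an isotopy in the collars, we may therefore assume that $\del Y$ is real analytic, that $G$ has no zero on it, and that the $r$ roots of $G$ are cyclically permuted along each of its components.

By \cite{Ahlfors}, there is a non-constant holomorphic function on $Y$ with modulus $1$ on $\del Y$. It has a zero, and it extends across $\del Y$ by reflection. Multiply it by a constant slightly larger than $1$, and apply Runge's theorem \cite[\S25]{Forster}. We obtain $F\in\OO(X)$ which has a zero in $Y$, with $|F|<1$ on $L$ and $|F|>1$ on $\del Y$. Fix thin disjoint annuli, with the components of $\del Y$ as cores, on which $|F|>1$ and $G\neq0$.

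Replace $q_r$ with $q_r-F^{rN}G$, and let $N\to\infty$. The change tends to $0$ on $L$. On the annuli, the eigenvalues are $F^N(G^{1/r}+o(1))$, so the annuli are $R_0$-walls for large $N$. On $\del Y$, the discriminant is asymptotic to a non-zero constant multiple of $(F^{rN}G)^{r-1}$. By Rouch\'e's theorem, the number of its zeros in $Y$ tends to infinity. This proves the density.

By Baire's theorem, $\BB^{\circ}=\bigcap_k(\BB'_k\cap\BB''_k)$ is dense in each slice. For $q\in\BB^{\circ}$, choose subsurfaces $Y$ successively, each time taking $k$ so large that $L_k$ contains the previous subsurface and its walls. Their walls form a system. The number of zeros of the discriminant in $Y$ is the total ramification of $\Sigma_Y\to Y$. By the Riemann-Hurwitz formula for the capped surfaces, the genus of $\Sigma_Y$ tends to infinity.
\hfill\qed

\vspace{.1in}
Theorem \ref{thm;main} follows from Theorem \ref{thm;generic}, Theorem \ref{thm;wall} and Proposition \ref{prop;consequence}.

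\subsection{Examples}

\subsubsection{Example 1}
\label{subsection;cover}

We prove Corollary \ref{cor;cover}. Let $\mu_0$ be a large multiple of a smooth conformal length element on $X_0$. Its pull back to any covering is uniform, and the points of $Z$ in any covering are at mutual distance at least $3$. Outside the $1/10$-neighbourhood of the critical values, the gap of $\Sigma_0$ is at least $b\mu_0$ for some $b>0$. Theorem \ref{thm;sparse} applies whenever $|\tau|\geq t_0/b$.

Similarly, it applies to $T^r=\tau\sin z\,(dz)^r$ on $\cnum$ for large $|\tau|$, with $\mu=|dz|$.

\subsubsection{Example 2}

Consider the smooth curve $T^r=z\cos z\,(dz)^r$ over $\cnum$. The circle $|z|=k\pi$ encloses $2k+1$ zeros of $z\cos z$. Its preimage is connected when $2k+1$ is prime to $r$. On the annulus around it with $w=\log(z/k\pi)$ and $m=1/(k\pi)$, the function $|\cos z|$ is bounded below, and $\gamma\geq ck^{1+1/r}|dw|$. For large such $k$, these annuli form a system of $R_0$-walls. Hence all the conclusions of Theorem \ref{thm;main} hold for this curve.

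\subsubsection{Example 3}
\label{subsection;LMexample}

Example 3 of \cite{LM3} is the Higgs bundle in the Hitchin section over $\cnum$ whose characteristic polynomial, in the coordinate $z$, is
\[
 T^3-AT-B,\qquad A=2az^2\sin z,\quad B=(z+1)^4\cos z\qquad(a\in\cnum).
\]
Uniqueness of the compatible harmonic metric is noted there for $a=0$. We show that it also holds for $a\neq0$.

Put $\varrho=4A^3/(27B^2)$. Where $\varrho$ stays away from $1$, the gap is at least a constant multiple of $|B|^{1/3}|dz|$. Fix $x_0\in\real$ with $\cos x_0\neq0$, and consider a small fixed neighbourhood of the boundary of the rectangle
\[
 Y_k=\{|\Re z-x_0|<2\pi k,\ |\Im z|<k\}.
\]
There, $|B|$ is at least a constant multiple of $k^4$. Near the horizontal sides, $|\varrho|\to\infty$ as $k\to\infty$. Near the vertical sides, $1/2\leq|\varrho|\leq2$ forces $|\Im z|=2\log k+O(1)$, and then
\[
 \arg\varrho=3\arg a+\pi\pm(\pi/2-\Re z)+o(1)\pmod{2\pi}.
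\]
For a general $x_0$, it follows that $\varrho$ stays away from $1$ on a neighbourhood of $\del Y_k$ of fixed width. Corollary \ref{cor;real} applies.

\subsubsection{Example 4}
\label{subsection;counter}

The curve $T^2=e^{2z}(dz)^2$ over $\cnum$ is smooth. It consists of two copies of $\cnum$, so $\TT(\Sigma)$ is a point. It has a harmonic metric with flat Chern connection, for which the eigenlines are orthogonal. The complete solution of the vortex equation gives another harmonic metric \cite[Theorem 4.2]{Li}. Its Chern connection is not flat, because $|e^z\,dz|$ is incomplete. Thus $\MM(\Sigma)$ has more than one point, although it has the \v{C}ech cohomology of a point by Theorem \ref{thm;phase}.

\end{document}
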